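\documentclass[11pt, journal, onecolumn, a4paper]{IEEEtran}
\usepackage{cite}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Li}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\good}{good}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{Coding with Arbitrarily Noisy Feedback\\ over Adversarial Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Noiseless feedback increases the rate at which a constant fraction of adversarial errors can be corrected. We show that the whole gain survives noise. Suppose that the receiver is passive and the sender sees the channel output only through a memoryless channel with linearly independent rows. Then the capacity under vanishing error probability equals the zero-error capacity with noiseless feedback. This holds for every alphabet, every set of permitted errors and every error fraction, and the common value has a single-letter formula. For binary channels, including the Z-channel, we find the exact point at which feedback becomes useful: the full capacity is attained if the total Shannon capacity of the $n$ feedback transmissions tends to infinity, however slowly, and nothing is gained if it stays bounded. We also show that the zero-error capacity is stable under a small constant fraction of adversarial errors in the feedback.
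\end{abstract}

\section{Introduction}
Consider a channel on which an adversary may change up to $\tau n$ of $n$ transmitted symbols. If the sender learns each received symbol before choosing the next one, then coding is equivalent to the R\'enyi--Ulam game of searching with lies. The Z-channel, on which only the error $1\to0$ is permitted, corresponds to the half-lie game~\cite{rivest}. Feedback changes the problem considerably. Without it, binary codes have rate zero for $\tau>1/4$, for symmetric as well as for asymmetric errors. With it, the binary symmetric channel admits a positive rate for all $\tau<1/3$, and Berlekamp~\cite{berlekamp} and Zigangirov~\cite{zigangirov} determined the optimal rate. Ahlswede, Deppe and Lebedev~\cite{adl} gave an upper bound for the $q$-ary symmetric channel and attained it for $\tau\ge1/q$. Other sets of permitted errors were studied in~\cite{ds,dlm}. For the Z-channel, Deppe, Lebedev, Maringer and Polyanskii~\cite{dlmp} achieved the rate
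\begin{equation}\label{eq:Z}
(1+\tau)-(1+\tau)\log(1+\tau)+\tau\log\tau ,
\end{equation}
which is positive for all $\tau<1$. They conjectured that it is optimal and proposed to study weaker forms of feedback.

All these strategies rely on the sender knowing the state of the receiver exactly. One wrong feedback symbol may leave the two with different partitions of the message set. It is therefore natural to ask how much of the gain is due to this idealization. In probabilistic models the idealization matters. For the Gaussian channel, any amount of Gaussian noise in uncoded feedback destroys the doubly exponential reliability of the noiseless schemes~\cite{klw}. For the binary symmetric channel, part of the gain in the error exponent is known to survive weak feedback noise~\cite{by}.

In the adversarial setting, most work has limited the amount of feedback while keeping it noiseless and letting the receiver encode it. The threshold $1/3$ survives with partial feedback~\cite{hkv} and even with $O(\log n)$ bits~\cite{ggz}. The zero-error capacity with $O(1)$ bits was found in~\cite{rjlp}. It equals the capacity of randomized codes without feedback against a causal adversary~\cite{djls,cjl}, and it meets the Hamming bound for small $\tau$. List decoding with feedback of vanishing rate is treated in~\cite{joshi}. Corrupted feedback from an active receiver appears in~\cite{wqc,gkz,eksz,gz}, where the question is the largest tolerable error fraction. For instance, if both directions share one budget of bit flips, this fraction is larger than $1/4$~\cite{eksz} and at most $13/47$~\cite{gz}. We know of no earlier scheme that attains the whole Berlekamp--Zigangirov curve, or the curve~\eqref{eq:Z}, with noisy uncoded feedback.

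\subsection{Our contribution}
Our receiver transmits nothing. The sender observes each output symbol through a memoryless channel $V_n$, and the parties share no randomness. The adversary knows the message, the current input and all past inputs, outputs and feedback symbols. For every set of permitted errors we define an explicit function $C(\tau)$ and prove the following.
\begin{enumerate}
\item If $V_n$ is any fixed channel with linearly independent rows, then the capacity is $C(\tau)$, exactly as with noiseless feedback (Theorems~\ref{th:lower} and~\ref{th:upper}). For example, if each feedback bit is flipped with probability $0.499$, the Z-channel still has capacity~\eqref{eq:Z}, and the binary symmetric channel still has the Berlekamp--Zigangirov capacity.
\item For binary alphabets there is a sharp dichotomy (Theorem~\ref{th:sharp}). Let $\Capa$ denote Shannon capacity. If $n\Capa(V_n)\to\infty$, then the capacity is $C(\tau)$. If $n\Capa(V_n)$ is bounded, it is the capacity without feedback.
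\item Every rate below $C(\tau)$ is achieved by a deterministic zero-error strategy that tolerates a positive fraction of adversarial errors in the feedback (Theorem~\ref{th:lower}).
\end{enumerate}
As a special case, $C(\tau)$ is the classical zero-error capacity with noiseless feedback. Thus~\eqref{eq:Z} is optimal, and the bound of~\cite{adl} is tight for all $\tau$.

The main idea is to make the receiver's state a \emph{continuous} function of a few empirical frequencies of the output. The sender can estimate such frequencies through any amount of noise, so he can follow the state without knowing a single output symbol. Several ingredients are borrowed. Picking a message from a list with a short hash goes back to~\cite{guruswami,langberg}, and repeated hashing is used for authentication in~\cite{nss}. Estimating the noise level from samples appears in~\cite{joshi}. Our walk on a tree is a continuous relative of the noisy search in~\cite{frpu} and of the rubber method~\cite{adl}, and our counting step adapts the Weight Algorithm of~\cite{dlmp}. The converse combines the babble-and-push attack~\cite{djls} with Berlekamp's three-message argument.

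\subsection{Outline}
Section~\ref{sec:prelim} defines the models and the function $C(\tau)$. Section~\ref{sec:lower} describes and analyzes the encoding strategy. Section~\ref{sec:upper} proves the matching upper bound and the dichotomy. Section~\ref{sec:concl} lists open questions.

\section{Preliminaries}\label{sec:prelim}
Logarithms are binary, $h(\cdot)$ is the binary entropy function, and $d_H$ is the Hamming distance. Let $\Q=\{0,\dots,q-1\}$ with $q\ge2$, and let $0<\tau\le1$. A \emph{channel} is a set $\Gamma\subseteq\Q^2$ of permitted input--output pairs that contains all pairs $(x,x)$. It is \emph{symmetric} if $\Gamma=\Q^2$.

The sender holds a message $m\in\M$. At time $i=1,\dots,n$ he chooses $x_i\in\Q$ as a function of $m$, the feedback $w^{i-1}=(w_1,\dots,w_{i-1})$ and his private coins. The adversary, who knows the strategy and $m,x^i,y^{i-1},w^{i-1}$, chooses $y_i$ with $(x_i,y_i)\in\Gamma$, subject to $d_H(x^n,y^n)\le\tau n$. Then the feedback symbol $w_i$ is produced. The receiver decodes from $y^n$ alone.

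\begin{definition}
Let $V=(V_n)$ be a sequence of discrete memoryless channels with input alphabet $\Q$, and let $w_i$ be drawn from $V_n(\cdot|y_i)$. We write $R_V(\tau)$ for the supremum of all $R$ such that $\lceil2^{Rn}\rceil$ messages can be sent with error probability tending to $0$, uniformly over messages and adversaries. The same quantity without feedback is $R_\emptyset(\tau)$.
\end{definition}

\begin{definition}
Let instead $w_i\in\Q$ be chosen by the adversary, subject to $d_H(y^n,w^n)\le\beta n$. We write $R(\tau,\beta)$ for the supremum of all $R$ such that, for all large $n$, a deterministic strategy sends $\lceil2^{Rn}\rceil$ messages and never errs.
\end{definition}

Thus $R(\tau,0)$ is the classical capacity error function with noiseless feedback. A small error probability has to be allowed in the first model. Indeed, if $V_n$ has no zero entry, then a strategy that never errs also works without feedback.

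\begin{definition}\label{def:inf}
The sequence $V$ is \emph{informative} if for all large $n$ there are real functions $u_a$, $a\in\Q$, such that for all $a,y\in\Q$ and $w\sim V_n(\cdot|y)$,
$$
\E\,u_a(w)=\ind[y=a],\qquad \operatorname{Var}u_a(w)\le\sigma_n^2=o(n).
$$
\end{definition}
A fixed channel with linearly independent rows is informative, because its matrix has a right inverse. So is an erasure channel that reveals each symbol with probability $\omega(1/n)$.

Put $c(x,x)=0$, put $c(x,y)=1$ for the other pairs in $\Gamma$, and put $c(x,y)=\infty$ outside $\Gamma$. We use the convention $z^\infty=0$ for $0<z\le1$. Let
$$
\theta=\begin{cases}
1/3&\text{if $\Gamma$ is symmetric and $q=2$},\\
1/2&\text{if $\Gamma$ is symmetric and $q\ge3$},\\
1&\text{if $\Gamma$ is not symmetric and any two inputs have a common output},\\
\infty&\text{otherwise}.
\end{cases}
$$

\begin{definition}
With $P$ ranging over the distributions on $\Q$, define
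\begin{equation}\label{eq:C}
G(z)=\min_P\max_{y\in\Q}\sum_{x\in\Q}P(x)z^{c(x,y)},\qquad
C(\tau)=\sup_{0<z<1}\log\frac{z^\tau}{\max\{G(z),z^\theta\}}.
\end{equation}
\end{definition}
The function $G$ is continuous on $(0,1]$ with values in $[1/q,1]$. Hence the supremum is unchanged if $z=1$ is allowed, and $0\le C(\tau)\le\log q$. As a supremum of linear functions, $C$ is convex, and so it is continuous for $\tau>0$.

For the Z-channel we have $\theta=1$ and $G(z)=1/(2-z)\ge z$. The best choice is $z=2\tau/(1+\tau)$, which gives~\eqref{eq:Z}. For symmetric channels $G(z)=(1+(q-1)z)/q$, and
$$
C(\tau)=\begin{cases}
\log q-h(\tau)-\tau\log(q-1)&\text{for }\tau\le\tau_*,\\
\max\{0,\theta-\tau\}\log(1/z_*)&\text{for }\tau\ge\tau_*.
\end{cases}
$$
Here $(\tau_*,z_*)$ equals $((3-\sqrt5)/4,\sqrt5-2)$ for $q=2$ and $(1/q,(q-1)^{-2})$ for $q\ge3$.

\section{Lower Bound on $R_V(\tau)$ and $R(\tau,\beta)$}\label{sec:lower}

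\begin{theorem}\label{th:lower}
For every channel $\Gamma$ and every $\tau$ the following hold.
\begin{enumerate}
\item[(a)] If $V$ is informative, then $R_V(\tau)\ge C(\tau)$.
\item[(b)] For every $R<C(\tau)$ there is $\beta>0$ such that $R(\tau,\beta)\ge R$.
\end{enumerate}
\end{theorem}

The sender works in three phases. First he transmits data until his estimates show that $m$ lies in a short list at the receiver. Then he transmits hash values, after which a \emph{label} of bounded length suffices to identify $m$. Finally he steers a continuous statistic of the output to a value that encodes the label. The receiver never has to detect the current phase, because the label tells him where to look.

\subsection{Encoding strategy}
Fix $0<R<C(\tau)$. By~\eqref{eq:C} there are $z\in(0,1)$ and a real number $\nu$ such that, with $\mu=-\log z$,
$$
\nu<\theta,\qquad G(z)<z^\nu,\qquad \gamma:=\nu-\tau-R/\mu>0.
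$$
Obtain $\bar c$ from $c$ by replacing $\infty$ with a constant $A\ge1$. We take $A$ so large that some distribution $P$ satisfies $\sum_xP(x)z^{\bar c(x,y)}\le z^\nu$ for all $y$. Set
$$
B=A+2\nu+1,\quad S=\lceil20/\gamma\rceil,\quad \epsilon=1/S,\quad
L=\left\lceil\frac{8\log q}{\mu\epsilon}\right\rceil,\quad D=\lceil8B/\epsilon\rceil .
$$
After these constants we choose, in this order, a large integer $K$, a small $\eta>0$, a small $\beta>0$ and a large $n$.

Let $d=\lceil\log\log n\rceil$ and $J=2^dD$, and let $b$ be the largest multiple of $3J$ with $Kb\le n$. We use $K$ \emph{blocks} of length $b$ and ignore the remaining $o(n)$ symbols. Let $y_{[j]}$ be the output of block $j$, and let $p_j$ be the fraction of errors in it. With $\Lambda=\log|\M|/(\mu b)$, the bound $\sum_jp_j\le\tau n/b$ gives, for large $n$,
\begin{equation}\label{eq:budget}
\sum_{j=1}^K(\nu-p_j)\ge\Lambda+\gamma K-1 .
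\end{equation}

\medskip
\textbf{Codebooks:}
A \emph{bias} is a number $\kappa\in\{0,1/S,2/S,\dots,1\}$ if $\Gamma$ is symmetric. Otherwise the only bias is $\kappa=0$. The \emph{credit} of a pair of symbols is
$$
\rho_\kappa(x,y)=\nu-\bar c(x,y)+\kappa\bigl(\nu-\ind[y\ne0]\bigr).
$$
The credit of two words of equal length is the average over their positions. Note that $|\rho_\kappa|\le B$.

There is a \emph{data word} $X_{j,\kappa}(m)\in\Q^b$ for each block $j$, bias $\kappa$ and message $m$. The list $\Li_j$ consists of all messages $m'$ for which there are a set $I\subseteq\{1,\dots,j-1\}$ and biases $\kappa_i$ with
\begin{equation}\label{eq:list}
\sum_{i\in I}\rho_{\kappa_i}\bigl(X_{i,\kappa_i}(m'),y_{[i]}\bigr)\ge\Lambda .
\end{equation}
It depends only on the output before block $j$. For each $l\in\{b,b/J\}$, each bias $\kappa$ and each string $a$ of $\lfloor\mu\epsilon l/4\rfloor$ bits, there is also a \emph{tag word} $X^l_\kappa(a)\in\Q^l$. Shorter strings are padded with zeros. Lemma~\ref{lem:codes} below provides words with two properties.
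\begin{enumerate}
\item[(C1)] $|\Li_j|\le n^2$ for all $j$ and all outputs.
\item[(C2)] For all $l$, $\kappa$ and $y\in\Q^l$, at most $L$ strings $a$ satisfy $\rho_\kappa(X^l_\kappa(a),y)\ge\epsilon/2$.
\end{enumerate}

\medskip
\textbf{Tag blocks:}
For a bit string $a$ and an element $\zeta$ of a field $\F_{2^\ell}$, let $H_\zeta(a)=\sum_ia_i\zeta^i$. Two distinct strings of length $s$ have the same hash value for at most $s$ choices of $\zeta$. We regard messages as strings of a common length at most $qn$. A \emph{tag block} with index $j$ and bias $\kappa$ produces a short \emph{key}. Its form depends on the model.

\emph{Random feedback noise.} Identify the block with the interval $[0,1]$ and cut it into $J$ equal \emph{chunks}. For $0\le k\le d$, put $D_k=2^kD$ and $\ell_k=2^k\lceil\sqrt K\rceil$. The times of \emph{level} $k$ are $0,1/D_k,2/D_k,\dots,1$. At each of them the sender draws a fresh uniform $\zeta\in\F_{2^{\ell_k}}$ and forms a \emph{digest} of level $k$. For $k=d$ the digest is $(\zeta,H_\zeta(m))$. For $k<d$ it consists of $\zeta$ and the values $H_\zeta(a)$ for all digests $a$ of level $k+1$ formed at strictly earlier times in this block. A digest of level $k$ has a known length, which is at most $(D_{k+1}+1)\ell_k\le3\cdot4^kD\ell_0$.

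In each chunk the sender transmits $X_\kappa^{b/J}(a)$, where $a$ is the concatenation of all digests of the block formed up to and including the start of the chunk. This is possible because $a$ has only $(\log n)^{O(1)}$ bits. The key consists of the $D+1$ digests of level $0$.

\emph{Adversarial feedback noise.} The sender forms the union of the lists $\Li_j$ over all outputs within distance $\beta n$ of the feedback so far. It has at most $n^22^{(h(\beta)+\beta\log q)n}$ elements. Let $\ell=\lfloor\mu\epsilon b/8\rfloor$. If $\beta$ is small, then $qn$ times this number is less than $2^\ell$. So for some $\zeta\in\F_{2^\ell}$ no other message in the union has the same hash value as $m$. The sender takes the first such $\zeta$ and transmits $X^b_\kappa(\zeta,H_\zeta(m))$. The key is specified in Lemma~\ref{lem:advtag} and takes at most $L(L+1)$ values.

In both models a label is a triple $(j,\kappa,\text{key})$. We number the possible labels by $\lambda\in\{0,\dots,N-1\}$, where $N\ge2$ is a power of two that does not depend on $n$ and satisfies $\log N=O(\sqrt K)$.

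\medskip
\textbf{The walk:}
This part is needed only for symmetric channels. Fix three \emph{signals} $\mathbf s_1,\mathbf s_2,\mathbf s_3\in\Q^b$. For $q\ge3$ they are the constant words $0,1,2$. For $q=2$ they are repetitions of $000$, $011$ and $101$. Any two signals are at distance $2\theta b$. The \emph{gains} of block $j$ are $g_i=\nu-d_H(\mathbf s_i,y_{[j]})/b$ for $i=1,2,3$. They satisfy $\nu-1\le g_i\le\nu$ and $g_i+g_k\le2(\nu-\theta)<0$ for $i\ne k$. Hence, for small $\eta$, every vector within $\eta$ of $(g_1,g_2,g_3)$ in each coordinate lies in
$$
\G=\{g\in[-1,1]^3:\ g_i+g_k\le0\text{ for }i\ne k\}.
$$

Let $\T$ be the following rooted metric tree. One edge, the \emph{stem}, joins the root to the top of a complete binary tree with $N$ pendant edges. The pendant edges are infinite rays, one for each label. All other edges have length $S+3$, so the rays start at distance $(S+3)\log N$ from the root. For $v\in\T$ let $|v|$ be its distance from the root. The \emph{progress} of $v$ towards a label $\lambda$ is $\pi_\lambda(v)=|\omega|-\dist(v,\omega)$, where $\omega$ is far out on ray $\lambda$.

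Lemma~\ref{lem:walk} below provides a continuous map $\Phi:\T\times\G\to\T$ with three properties.
\begin{enumerate}
\item[(W1)] If $|v|\le S$, then $|\Phi(v,g)|=\max\{0,|v|+g_1\}$.
\item[(W2)] If $|v|>S$, there is an index $i$ with $|\Phi(v,g)|\le|v|-g_i$ for all $g\in\G$.
\item[(W3)] For all $v$ and $\lambda$, there is an index $i$ with $\pi_\lambda(\Phi(v,g))\ge\pi_\lambda(v)+g_i$ for all $g\in\G$.
\end{enumerate}
The receiver starts at the root $v_0$ and computes $v_j=\Phi(v_{j-1},g)$ from the gains $g$ of block $j$. The sender computes $\hat v_j$ in the same way from estimated gains, replacing an estimate outside $\G$ by the zero vector. Put $r_j=|\hat v_j|$. For channels that are not symmetric, put $r_j=0$.

\medskip
\textbf{Estimates:}
Every quantity that the sender needs has the form $F=\frac1b\sum_if_i(y_i)$, where $|f_i|\le B$ and he knows $f_i$ before $w_i$ is produced. He estimates it by
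$$
\hat F=\frac1b\sum_i\sum_{a\in\Q}f_i(a)u_a(w_i).
$$
Here $u_a$ is taken from Definition~\ref{def:inf} in the random model, and $u_a(w)=\ind[w=a]$ in the adversarial model. For each block he estimates the gains and the credit of the word he has sent. If $\theta=1$, he also estimates the running count $Z_i$ defined below. In the adversarial model he estimates, in addition, the credits of all tag words. A transmission is \emph{accurate} if all these estimates are within $\eta$ of the true values.

We require $\eta\le\min\{1/K,\,1/(4N),\,\epsilon/(9(L+1))\}$. For symmetric channels, $v_K$ is a continuous function of the $K$ gain vectors, and $\G^K$ is compact. By uniform continuity we may take $\eta$ so small, independently of $n$, that every accurate transmission satisfies
\begin{equation}\label{eq:track}
\dist(v_K,\hat v_K)\le1 .
\end{equation}

\medskip
\textbf{Data phase and tag phase:}
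Consider a block $j$ in one of these two phases. If $r_{j-1}>S$, the sender transmits the signal given by (W2) for $\hat v_{j-1}$. We call this a \emph{reset block}. Otherwise he uses the bias $\kappa=\lfloor r_{j-1}\rfloor/S$. In the data phase he then transmits $X_{j,\kappa}(m)$, and in the tag phase he transmits a tag block.

The data phase ends as soon as the estimated credits of the data blocks add up to at least $\Lambda+1$. The tag phase ends with the first tag block whose estimated credit is at least $2\epsilon$. This block defines the label $\lambda$.

\medskip
\textbf{Label phase:}
There are three cases.
\begin{itemize}
\item If $\theta=\infty$, two inputs have no common output. The sender uses them to write $\lambda$ in binary at the end of block $K$.
\item If $\theta=1$, fix a pair $(x^*,y^*)\notin\Gamma$. Let $Z_i$ be $1/b$ times the number of symbols $y^*$ in $y^i$. Let $Z^*$ be the least number that exceeds the current estimate of this count and is congruent to $\lambda/N$ modulo $1$. The sender transmits $y^*$ until $\hat Z_i\ge Z^*$, and $x^*$ from then on. The receiver rounds $NZ_{Kb}$ to the nearest integer and reduces it modulo $N$.
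\item If $\Gamma$ is symmetric, then in each block $j$ the sender transmits the signal given by (W3) for $\hat v_{j-1}$ and $\lambda$. The receiver takes the label of the ray containing $v_K$.
\end{itemize}
Given the label, the receiver decodes as described in Lemma~\ref{lem:randtag} or Lemma~\ref{lem:advtag}.

\subsection{Analysis of the strategy}
We first construct the codebooks and the walk. The bias has the following purpose. While data are being sent, the adversary may push the walk away from the root, and this has to be undone later. A biased codebook makes exactly those outputs carry more information.

\begin{lemma}\label{lem:codes}
For large $n$ there are words satisfying (C1) and (C2).
\end{lemma}
\begin{proof}
We claim that for each bias $\kappa$ there is a distribution $P_\kappa$ with
\begin{equation}\label{eq:mgf}
\sum_xP_\kappa(x)2^{\mu\rho_\kappa(x,y)}\le1\qquad\text{for all }y\in\Q.
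\end{equation}
For $\kappa=0$ this holds by the choice of $A$. So let $\Gamma$ be symmetric, and put $\psi(y)=z^{\nu+\kappa(\nu-\ind[y\ne0])}$. Then~\eqref{eq:mgf} says that $z+(1-z)P_\kappa(y)\le\psi(y)$. Such a distribution exists if $\psi(y)\ge z$ for all $y$ and $\sum_y\psi(y)\ge1+(q-1)z=qG(z)$. The first condition holds because $2\nu<1$. The second follows from the inequality of the means and $\nu<1-1/q$:
$$
\frac1q\sum_y\psi(y)\ge z^{\nu+\kappa(\nu-1+1/q)}\ge z^\nu>G(z).
$$

Draw all symbols of all words independently, using $P_\kappa$ for words with bias $\kappa$. Fix the output, the set $I$ and the biases $\kappa_i$. By~\eqref{eq:mgf} and Markov's inequality, a given message satisfies~\eqref{eq:list} with probability at most $2^{-\mu b\Lambda}=1/|\M|$. So the probability that $n$ or more messages do so is at most $1/n!$. There are at most $q^n$ outputs and $(S+2)^K$ choices of $I$ and the biases. Hence, with probability $1-o(1)$, all lists have size at most $n(S+2)^K\le n^2$.

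Similarly, a given tag word has credit at least $\epsilon/2$ with a given $y\in\Q^l$ with probability at most $2^{-\mu\epsilon l/2}$. The probability that $L$ tag words do so is at most $2^{-L\mu\epsilon l/4}\le q^{-2l}$. A union bound over $l$, $\kappa$ and $y$ gives (C2).
\end{proof}

\begin{lemma}\label{lem:walk}
There is a continuous map $\Phi:\T\times\G\to\T$ satisfying (W1)--(W3).
\end{lemma}
\begin{proof}
Give each edge $e$ two distinct indices from $\{1,2,3\}$: an index $i_e$ for the direction away from the root, and an index $i'_e$ for the direction towards it. Start with $i_e=1$ on the stem. The two edges below an edge $e$ receive, as their outward indices, the two indices other than $i'_e$. Then the three directions leaving any branch point have three different indices. We define $\Phi$ by two rules.

\emph{Rule 1: $v$ is within distance $1$ of a branch point $u$.} For a point $v'$ within distance $2$ of $u$, let $\xi_i(v')=\dist(u,v')$ if $v'$ lies in direction $i$ from $u$, and let $\xi_i(v')=-\dist(u,v')$ otherwise. Any two of the three numbers $\xi_i(v)+g_i$ have a nonpositive sum, so at most one of them is positive. If $\xi_i(v)+g_i>0$, let $\Phi(v,g)$ be the point at this distance from $u$ in direction $i$. If none is positive, let $\Phi(v,g)=u$. The same pairwise inequalities give
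\begin{equation}\label{eq:tripod}
\xi_k(\Phi(v,g))\ge\xi_k(v)+g_k\qquad\text{for }k=1,2,3.
\end{equation}

\emph{Rule 2: $v$ is at distance at least $1$ from all branch points.} Let $v$ lie on the edge $e$, at distance $r$ from the end nearer to the root. Put $t=0$ if $e$ is a ray, and $t=\min\{1,\max\{0,r-S-1\}\}$ otherwise. Move $v$ along $e$ to the position
$$
\max\{0,\ r+(1-t)g_{i_e}-t\,g_{i'_e}\}.
$$
The truncation at $0$ can matter only within distance $1$ of the root. Apart from it, the outward displacement is at least $g_{i_e}$ and at most $-g_{i'_e}$, because $g_{i_e}\le-g_{i'_e}$.

Each rule is continuous on its closed domain. If $v$ is at distance exactly $1$ from a branch point, in direction $i$, then both rules move it to distance $1+g_i$ in that direction. Hence $\Phi$ is continuous.

Property (W1) is immediate from Rule~2. For (W2) and (W3), let $\pi$ be the function $-|\cdot|$ or $\pi_\lambda$. Near a branch point, $\pi$ differs by a constant from $\xi_k$, where $k$ is the direction leading to the root or to ray $\lambda$. So under Rule~1 the index $k$ works by~\eqref{eq:tripod}. On each edge $\pi$ has slope $\pm1$. Under Rule~2 we take $i_e$ if $\pi$ increases outwards, and $i'_e$ otherwise. The truncation does not occur in (W2) and can only help in (W3).
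\end{proof}

\begin{lemma}\label{lem:main}
Let $K$ be large. In every accurate transmission the tag phase ends with a block $j<K$ of credit at least $\epsilon$, we have $m\in\Li_j$, and the receiver finds the label.
\end{lemma}
\begin{proof}
Let $\Psi(r)=\int_0^r\min\{1,s/S\}\,ds$ for $r\ge0$, and $\Psi(r)=0$ for $r<0$. This function is nondecreasing and satisfies
$$
\Psi(r)\ge r-S,\qquad \Psi(r+x)\le\Psi(r)+\Psi'(r)x+\epsilon\quad\text{for }|x|\le1.
$$
Let $\rho^{(j)}$ be the true credit of the word sent in block $j$, with $\rho^{(j)}=0$ for a reset block. We claim that every block of the first two phases satisfies
\begin{equation}\label{eq:step}
\nu-p_j\le\rho^{(j)}-\bigl(\Psi(r_j)-\Psi(r_{j-1})\bigr)+3\epsilon .
\end{equation}
If $\Gamma$ is not symmetric, then $\rho^{(j)}=\nu-p_j$ and the claim is trivial. Let $\Gamma$ be symmetric. In a data or tag block we have $\rho^{(j)}=\nu-p_j+\kappa g_1$ and $|\Psi'(r_{j-1})-\kappa|\le\epsilon$. By (W1),
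$$
\Psi(r_j)-\Psi(r_{j-1})\le\kappa\hat g_1+2\epsilon\le\kappa g_1+3\epsilon .
$$
In a reset block the transmitted signal has gain $\nu-p_j$, and $\Psi'(r_{j-1})=1$. So (W2) gives $\Psi(r_j)-\Psi(r_{j-1})\le-(\nu-p_j)+2\epsilon$. This proves~\eqref{eq:step}.

Since $K\eta\le1$, the true credits of the data blocks never add up to more than $\Lambda+2+B$. When the data phase ends they add up to at least $\Lambda$, so $m$ belongs to all later lists. A tag block that does not end the tag phase has credit at most $3\epsilon$. One that ends it has credit between $\epsilon$ and $B$. Summing~\eqref{eq:step} up to any block $j$ of the first two phases, we obtain
$$
\sum_{i\le j}(\nu-p_i)\le\Lambda+2+2B+6\epsilon K-\Psi(r_j).
$$
Subtract this from~\eqref{eq:budget} and use $\epsilon\le\gamma/20$. For $K\ge5(2B+3)/\gamma$ we get
\begin{equation}\label{eq:surplus}
\sum_{i>j}(\nu-p_i)\ge\gamma K/2+\Psi(r_j).
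\end{equation}
This is impossible for $j=K$. So the tag phase ends with some block $j<K$, and~\eqref{eq:surplus} holds for this $j$. If $\theta=\infty$, nothing more is needed.

Let $\theta=1$. If the sender transmitted $y^*$ until the end, the count would grow by $\sum_{i>j}(1-p_i)\ge\gamma K/2>1+2\eta$. So its estimate reaches $Z^*$ at some time up to $Kb$. The input $x^*$ cannot produce $y^*$, and therefore $Z^*-\eta\le Z_{Kb}\le Z^*+\eta+1/b$. Since $\eta\le1/(4N)$, rounding gives $\lambda$.

Let $\Gamma$ be symmetric. We have $\pi_\lambda(\hat v_j)\ge-r_j$. By (W3), \eqref{eq:surplus} and~\eqref{eq:track},
$$
\pi_\lambda(v_K)\ge-r_j+\sum_{i>j}(\nu-p_i-\eta)-1\ge\gamma K/2-S-2 .
$$
For large $K$ this exceeds $(S+3)\log N=O(\sqrt K)$. Hence $v_K$ lies in the interior of ray $\lambda$.
\end{proof}

It remains to recover $m$ from the label. In the random model the sender does not know which chunks got through, and the key is far too short to hash $m$ directly. The levels overcome both difficulties.

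\begin{lemma}\label{lem:randtag}
In the random model, the following holds outside an event of probability at most $96KLD^4\ell_02^{-\ell_0}+o(1)$. Whenever a tag block $j$ has credit at least $\epsilon$ and $m\in\Li_j$, the receiver can find $m$ from the label of this block.
\end{lemma}
\begin{proof}
For each chunk, the receiver lists the at most $L$ strings whose tag words have credit at least $\epsilon/2$. Let $k<d$, let $T$ be a time of level $k$, and let $T'<T$ be a time of level $k+1$. A \emph{candidate} for $(k,T,T')$ is a value that occurs, in the position of the level-$(k+1)$ digest of time $T'$, in the lists of at least $J/D_k$ chunks inside $[T',T]$. The lists have at most $LJ$ entries in total, so there are at most $LD_k$ candidates. For a digest of level $d$, the candidates are the messages in $\Li_j$.

Say that a \emph{collision} occurs if, for the seed $\zeta$ of some digest, one of its false candidates has the same hash value as the true one. The candidates and the true value are determined before $\zeta$ is drawn. So in a given tag block a collision has probability at most
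$$
\sum_{k<d}(D_k+1)\,D_{k+1}\cdot LD_k\cdot\frac{3\cdot4^{k+1}D\ell_0}{2^{\ell_k}}\ +\ (J+1)\,n^2\,\frac{qn}{2^{\ell_d}} .
$$
We may assume $\ell_0\ge6$. As $\ell_k\ge(k+1)\ell_0$, the $k$-th term of the sum is at most $48LD^4\ell_02^{-\ell_0}2^{-k}$. The last term is $o(1)$, because $2^{\ell_d}\ge n^6$. A union bound over the $K$ blocks gives the stated probability.

Suppose that there is no collision. The key contains all digests of level $0$. Whenever the receiver knows a digest, he accepts each of its candidates that has the hash value recorded in it. Everything he accepts is correct.

Call a chunk \emph{good} if the word sent in it has credit at least $\epsilon/2$. Let $\good(T)$ be the total length of the good chunks in $[T,1]$. The block has credit at least $\epsilon$, so $\good(0)\ge\epsilon/(2B)\ge4/D$. Put $\phi_k=\frac4D(1-2^{-k})$. We show by induction on $k$ that the receiver learns every digest of level $k$ whose time $T$ satisfies $\good(T)\ge\phi_k$.

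This is clear for $k=0$. Let $T'$ be a time of level $k+1$ with $\good(T')\ge\phi_{k+1}=\phi_k+2/D_k$. Let $T$ be the last time of level $k$ with $\good(T)\ge\phi_k$. Its digest is known, and $\good(T)\le\phi_k+1/D_k$. Hence $T'<T$, and $[T',T]$ contains at least $J/D_k$ good chunks. The list of each of them contains the true digest of time $T'$. This digest is therefore a candidate and is accepted.

In particular, the receiver learns the digest of level $d$ at time $0$, which identifies $m$ in $\Li_j$.
\end{proof}

\begin{lemma}\label{lem:advtag}
In the adversarial model, let the transmission be accurate, let block $j$ end the tag phase, and let $m\in\Li_j$. Then the sender can compute a key, taking at most $L(L+1)$ values, such that the receiver can find $m$ from the label.
\end{lemma}
\begin{proof}
By (C2), at most $L$ tag words have estimated credit at least $3\epsilon/4$. Cut $[3\epsilon/4,\epsilon)$ into $L+1$ equal half-open intervals. One of them contains no estimated credit. Let $\vartheta$ be its midpoint. Since $\eta<\epsilon/(8(L+1))$, the strings with estimated credit above $\vartheta$ are exactly those with true credit above $\vartheta$. There are at most $L$ of them, and the transmitted string is one of them. The key is the index of the interval together with the rank of the transmitted string in this set. From it the receiver obtains $(\zeta,H_\zeta(m))$, which identifies $m$ in $\Li_j$ by the choice of $\zeta$.
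\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
(a) For each estimated quantity, $\hat F-F$ is a sum of at most $n$ martingale differences, each with conditional variance at most $(qB\sigma_n/b)^2$. There are at most $4K$ block quantities and one running count. By Kolmogorov's inequality for martingales, the transmission fails to be accurate with probability at most
$$
(4K+1)\,\frac{q^2B^2\sigma_n^2\,n}{\eta^2b^2}=o(1).
$$
By Lemmas~\ref{lem:main} and~\ref{lem:randtag}, the error probability is at most $96KLD^4\ell_02^{-\ell_0}+o(1)$, uniformly over messages and adversaries. Here $\ell_0=\lceil\sqrt K\rceil$, while $L$ and $D$ do not depend on $K$. If $K$ tends to infinity slowly enough with $n$, the error probability tends to $0$.

(b) Every estimate satisfies $|\hat F-F|\le2B\beta n/b$, which is at most $\eta$ for small $\beta$. So every transmission is accurate, and Lemmas~\ref{lem:main} and~\ref{lem:advtag} show that the receiver never errs.
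\end{proof}

\section{Upper Bound on $R_V(\tau)$ and $R(\tau,\beta)$}\label{sec:upper}

\begin{theorem}\label{th:upper}
Let $R>C(\tau)$. For large $n$, every randomized strategy with noiseless feedback and at least $2^{Rn}$ messages has error probability bounded away from $0$. Consequently, for every informative $V$,
$$
R_V(\tau)=\lim_{\beta\to0}R(\tau,\beta)=R(\tau,0)=C(\tau).
$$
\end{theorem}

For an input distribution $P$ and a stochastic matrix $W$ supported on $\Gamma$, let $I(P,W)$ be the mutual information, and let $e(P,W)$ be the probability that input and output differ.

\begin{lemma}\label{lem:onestep}
For every $\tau>0$ and every $P$ there are $\alpha\in[0,1]$ and $W$ such that
$$
\alpha\,e(P,W)+(1-\alpha)\theta\le\tau,\qquad\alpha\,I(P,W)\le C(\tau).
$$
For $\theta=\infty$ this is to be read with $\alpha=1$ and $0\cdot\infty=0$.
\end{lemma}
\begin{proof}
The pairs $(e,I)$ with $e\ge e(P,W)$ and $I\ge I(P,W)$ for some $W$ form a convex set. Let $\mathcal A$ be the convex hull of this set and the quadrant $\{e\ge\theta,\,I\ge0\}$, which is empty if $\theta=\infty$. The set $\mathcal A$ is closed, being the sum of a compact set and the nonnegative quadrant. We have to show that $(\tau,C(\tau))\in\mathcal A$.

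If not, a linear form with nonnegative coefficients strictly separates this point from $\mathcal A$. The coefficient of $I$ is nonzero, because the identity matrix has $e=0$. So for some $\mu\ge0$ we have $I+\mu e>C(\tau)+\mu\tau$ on $\mathcal A$. Put $z=2^{-\mu}$. By the minimax theorem there is a distribution $Q$ with $\sum_yQ(y)z^{c(x,y)}\ge G(z)$ for all $x$. Let $W(y|x)$ be proportional to $Q(y)z^{c(x,y)}$. Then
$$
I(P,W)+\mu\,e(P,W)\le\E\log\frac{W(y|x)}{Q(y)z^{c(x,y)}}\le-\log G(z).
$$
Hence $-\log G(z)>C(\tau)+\mu\tau$. If $\theta<\infty$, then also $\mu\theta>C(\tau)+\mu\tau$. This contradicts~\eqref{eq:C}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Choose $0<\tau'<\tau$ with $C(\tau')<R$, and let the message $m$ be uniform. The adversary first plays $n$ rounds and keeps a record. In each round, let $P$ be the conditional distribution of the next input given the record. The adversary takes $\alpha$ and $W$ from Lemma~\ref{lem:onestep} for $P$ and $\tau'$. With probability $\alpha$ it passes the next input through $W$ and records the output. Otherwise it records a blank, and the channel is not used in this round. After every $\lceil\sqrt n\rceil$ rounds, and after the last one, it also records the number of errors so far.

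Let $U$ be the final record. By the chain rule and data processing,
$$
I(m;U)\le nC(\tau')+O(\sqrt n\log n).
$$
Charge $1$ for each error and $\theta$ for each blank. Given the record, the expected charge of a round is at most $\tau'$. The charge of a group of $\lceil\sqrt n\rceil$ rounds is at most $\lceil\sqrt n\rceil$, and it is determined by the record at the end of the group. By Azuma's inequality, the total charge is at most $\tau n-1$ with probability $1-o(1)$.

Let $r$ be the number of blanks, so that $r$ channel uses remain. The \emph{state} of the sender consists of his message and all his coins. The adversary draws two further states independently from the conditional distribution given $U$, and puts the three senders in uniformly random order. It runs all three on the common future output, which it chooses by the following rule. The rule ensures that two of them suffer at most $\theta r+1$ further errors, all permitted.
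\begin{itemize}
\item If $\theta=\infty$, then $r=0$ and there is nothing to do.
\item If $\theta=1$, choose a common output of the first two inputs.
\item If $\theta=1/2$, copy the first sender $\lfloor r/2\rfloor$ times, and then copy the second.
\item If $\theta=1/3$, output the majority until two senders have at least $k=\lceil r/3\rceil$ further errors each. From then on copy the one who reached $k$ last. A majority step causes at most one error in total, so the remaining sender ends with at most $r-2k\le k$ further errors. If the switch never happens, two senders stay below $k$.
\end{itemize}
The actual adversary follows this plan as long as it is admissible for the true sender, and otherwise stops making errors.

In the unrestricted process, the position of the true sender is uniform and independent of the record, the ordered states and the output. Suppose that the total charge is at most $\tau n-1$ and that the three messages are distinct. Then the output is admissible for two senders, and the receiver is wrong for at least one of them. So the error probability is at least $\frac13\Pr[\text{the three messages are distinct}]-o(1)$.

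Let $\varphi(U)$ be the posterior probability that $m$ is not one of the two most likely messages. Given $U$, the three messages are distinct with probability at least $\varphi(U)^2$. Moreover, the conditional entropy of $m$ given $U$ is at most $\log3+\E\varphi\cdot\log|\M|$, so $\E\varphi\ge1-C(\tau')/R-o(1)$. By convexity, the error probability is at least $\frac13(1-C(\tau')/R)^2-o(1)$.

A sender with noiseless feedback can simulate $V_n$ with his own coins, and $R(\tau,\beta)$ is nonincreasing in $\beta$. So the equalities follow from Theorem~\ref{th:lower}.
\end{proof}

We finally determine, for binary alphabets, how weak the feedback may be.

\begin{theorem}\label{th:sharp}
Let $q=2$, and let $V$ be any sequence of feedback channels. Then
$$
R_V(\tau)=\begin{cases}
C(\tau)&\text{if }n\Capa(V_n)\to\infty,\\
R_\emptyset(\tau)&\text{if }n\Capa(V_n)=O(1).
\end{cases}
$$
\end{theorem}
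\begin{proof}
Let $V^0,V^1$ be the two rows of $V_n$, and let $\bar V$ be their average. Discard the symbols with $\bar V(w)=0$, and put
$$
f=\frac{V^1-V^0}{V^1+V^0},\qquad\Delta=\sum_w\bar V(w)f(w)^2 .
$$
For uniform input the mutual information is $I_0=\sum_w\bar V(w)\bigl(1-h(\frac{1+f(w)}2)\bigr)$, which lies between $\Delta/2$ and $\Delta$. The capacity is at least $I_0$. It is at most the larger of the two divergences of the rows from $\bar V$, and hence at most $2I_0$. Therefore $\Delta/2\le\Capa(V_n)\le2\Delta$.

Suppose that $n\Delta\to\infty$. The function $f$ has mean $\Delta$ under $V^1$ and mean $-\Delta$ under $V^0$. Its second moment is at most $2\Delta$ under both. So $u_1=(1+f/\Delta)/2$ and $u_0=1-u_1$ satisfy Definition~\ref{def:inf} with $\sigma_n^2=1/(2\Delta)=o(n)$, and Theorem~\ref{th:upper} applies.

Suppose that $n\Delta=O(1)$. Then $Q=V^0V^1/((1-\Delta)\bar V)$ is a probability distribution. Summing over its support, we have
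$$
\sum_w\frac{Q(w)^2}{V^0(w)}+\sum_w\frac{Q(w)^2}{V^1(w)}=\frac2{1-\Delta}.
$$
Each sum is at least $1$, so each is at most $(1+\Delta)/(1-\Delta)$. Take a strategy with feedback and error probability $\delta_n\to0$. Let the sender run it on symbols $w_i$ that he draws from $Q$ himself. This is a strategy without feedback. For any message and adversary, the likelihood ratio of the new process to the old one is $\prod_iQ(w_i)/V_n(w_i|y_i)$. Its second moment under the old process is at most $((1+\Delta)/(1-\Delta))^n=O(1)$. By the Cauchy--Schwarz inequality, the new error probability is $O(\sqrt{\delta_n})$. Hence $R_V(\tau)\le R_\emptyset(\tau)$. The reverse inequality holds because the sender may ignore the feedback.
\end{proof}

\begin{remark}
The two cases are far apart. For the Z-channel and the binary symmetric channel, $R_\emptyset(\tau)=0$ when $\tau>1/4$. To see this, sort the words into classes of weights of width $\delta n$, and take the class in which the transmitted word $X$ is most likely to lie. The adversary draws an independent copy $X'$ conditioned on this class and outputs the bitwise product of $X$ and $X'$. Two independent words from the class have expected distance at most $n/2$. So, with probability bounded away from $0$, the two words carry different messages and are both within distance $(1/4+\delta)n$ of the output. By symmetry the receiver then errs at least half of the time.
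\end{remark}

\section{Conclusion}\label{sec:concl}
Against a constant fraction of adversarial errors, the capacity with noiseless feedback does not depend on the feedback being noiseless. It is attained with a passive receiver and arbitrarily noisy observations of the output. In the binary case, any unbounded total feedback capacity suffices, and a bounded one is worthless.

Three questions remain open. Our codebooks are chosen at random and decoded by exhaustive search, so we do not obtain efficient algorithms. For adversarial feedback errors we have determined only the limit of $R(\tau,\beta)$ as $\beta\to0$, and not its value for a given $\beta>0$. Finally, for $q\ge3$ we do not know the capacity when the feedback channel has rank strictly between $1$ and $q$.

\end{document}
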